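\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{{\rm e}}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Gr}{\mathfrak G}

\begin{document}

\title[The Lorentz Mirror Model in High Dimensions]{Infinite Trajectories and Diffusion\\ in the High-Dimensional Lorentz Mirror Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Lorentz mirror model on $\Z^d$, in which a ray of light moves deterministically among random mirrors of density $p$. Infinite trajectories are conjectured to exist if $d\geq3$ and $p$ is small. We show that there is $d_0$ such that, for $d\geq d_0$ and every $p\in(0,1]$, the trajectory is infinite with probability at least $1-d^{-1/2}$. Conditioned on this event, it scales to a non-degenerate Brownian motion. The proof treats the ray as a sequence of interacting legs and bootstraps a bound on its transition kernel, as in the lace expansion for self-repellent bridges. The interaction is not repulsive, and a resampling inequality takes over the role of repulsion.
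\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Background.}
A particle moving among fixed random scatterers is expected to diffuse, although its motion involves no fresh randomness. The {\em Lorentz mirror model} \cite{RC88} is a lattice version of this situation. Since its trajectories can close up, the first question is whether any of them is infinite. A well-known conjecture says that all of them are finite in $d=2$, while infinite ones exist in $d\geq 3$ at small density; see \cite[Section 13.3]{G99} and \cite{EGH25}.

We start from the observation that a trajectory, averaged over the mirrors, is a random path whose legs interact only where they meet. Bolthausen, K\"onig and Mukherjee \cite{BKM24} took this view of the cycles of a Bose gas and controlled them in high dimensions by a self-improving bound on their Green function. We likewise cut the ray into legs, and we prove the conjecture in all sufficiently high dimensions, at all densities.

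\subsection{The Model.}
Fix $p\in(0,1]$. Every site of $\Z^d$ is independently {\em occupied} with probability $p$ and {\em empty} otherwise. At an occupied site, the $2d$ incident edges are paired by an independent uniform perfect matching, the {\em mirror}. At an empty site, opposite edges are paired. We call this configuration the {\em environment} $\omega$.

The pairings split the edges of $\Z^d$ into closed and doubly infinite trails. Let $S_0=0$, let $S_1$ be an independent uniform neighbour of $0$, and determine the {\em ray} $(S_k)_{k\in\Z}$ by requiring that the edges $S_{k-1}S_k$ and $S_kS_{k+1}$ are paired at $S_k$. Let $\tau\leq\infty$ be the number of edges of its trail. Thus $S_0,\dots,S_k$ uses no edge twice if and only if $k\leq\tau$.

\subsection{Our Purpose.}
The mean free path is of order $1/p$. During a limited number of collisions the ray can be compared with a Markov process. We are interested in {\em infinite} times at {\em fixed} $p$ and $d$. Then the ray meets its own past again and again, on all scales. After such a meeting it might be caught in a tangle, or be led back along its earlier course. Our task is to exclude both effects with an accuracy that does not deteriorate from one scale to the next.

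\subsection{Main Results.}

\begin{theorem}[Infinite trajectories]\label{thm-inf}
There is $d_0$ such that, for every $d\geq d_0$ and every $p\in(0,1]$,
$$
\P(\tau=\infty)\geq 1-d^{-1/2}\qquad\text{and}\qquad \P(t/p\leq\tau<\infty)\leq t^{-100}\quad\text{for all }t\geq d.
$$
\end{theorem}

By the ergodic theorem, almost every environment therefore has a positive density of edges on infinite trails. Our second result describes these trails.

\begin{theorem}[Invariance principle]\label{thm-clt}
Let $d\geq d_0$ and $p\in(0,1]$. There is $\sigma=\sigma(d,p)\in(0,\infty)$ such that, under $\P(\,\cdot\,|\,\tau=\infty)$, the process $(N^{-1/2}S_{\lfloor Nt\rfloor})_{t\geq0}$ converges in distribution to $\sigma B$ as $N\to\infty$, where $B$ is a standard Brownian motion in $\mathbb R^d$.
\end{theorem}

The dimension $d_0$ does not depend on $p$. It is very large, and we have not computed it. The conjecture is not settled here for $3\leq d<d_0$.

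Section~\ref{sec-disc} discusses earlier work and the method. In Section~\ref{sec-main} we prove Theorem~\ref{thm-inf}, assuming a short-time estimate and three lemmas, which are established in Sections~\ref{sec-short} and~\ref{sec-gates}. Theorem~\ref{thm-clt} is proved in Section~\ref{sec-clt}. Section~\ref{sec-tech} collects elementary estimates that are used throughout.

\section{Background and Discussion}\label{sec-disc}

\subsection{Lorentz Gases.}
If every site of $\Z^2$ carries one of the two diagonal mirrors, chosen uniformly, then all trajectories are finite by comparison with critical percolation \cite{G99,BT92}. Kozma and Sidoravicius \cite{KS15} showed that the planar ray reaches distance $n$ with probability at least of order $1/n$. Escape to infinity and a central limit theorem are known for random labyrinths, where some sites redirect the ray with fresh randomness at each visit \cite{BG99}. For the continuum random Lorentz gas, Lutsko and T\'oth \cite{LT20} proved an invariance principle in a joint limit of low density and long time.

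The closest result that we know of is due to Elboim, Gloria and Hern\'andez \cite{EGH25}. For $d\geq4$ and $p\downarrow0$, they show that the ray is diffusive, and with high probability not yet closed, at time $p^{-M}$ for every $M>1$. Their range of dimensions is much better than ours, but their time horizon is finite for each $p$. We know of no earlier proof that $\P(\tau=\infty)>0$ for any $d\geq2$ and $p>0$.

\subsection{Legs and Laces.}
The lace expansion \cite{BS85}, in the form given to it in \cite{BHK18,BKM24}, assumes a bound on the Green function and returns a better one. In \cite{BKM24} the interacting objects are whole legs. The expansion factorizes at breakpoints, and a part without breakpoints is bounded by a diagram of independent pieces, each controlled by the assumed bound. We take the division into legs from \cite{BKM24}. Our legs have the length of the mean free path, which makes the estimates uniform in $p$. Breakpoints resemble our {\em gates}, and laces our {\em chains of ears}.

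In \cite{BKM24} the pieces of a diagram are made independent by dropping the repulsion between them. This is not possible here, since a second visit to a site can have a larger weight than the first. We instead resample the environment along the earlier pieces. Only few sites change, and between visits to these sites the ray follows a trajectory of a fresh environment (Lemma~\ref{lem-chain}). This costs a fixed power of the time for each piece, which high dimension allows us to absorb. We use only upper bounds by diagrams, and no exact convolution equation.

\subsection{Other Ingredients.}
Induction over time scales, stationarity along the trajectory, and times at which the past is sparse are central in the work of Elboim and Sly on the interchange process \cite{ES22} and in \cite{EGH25}. Gates are relatives of these times, and of the cut times in \cite{BSZ03}. At gates we apply the pivot moves of \cite{MS88}. Symmetries were used to delocalize the endpoint of the self-avoiding walk in \cite{DGHM16}, and the truncation of memory goes back to \cite{BS85}. Apart from textbook facts, we quote only the Littlewood--Offord inequality \cite{E45} and the martingale approximation of \cite{MW00,PU05}.

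\section{Proof of Theorem~\ref{thm-inf}: Estimates on the Transition Kernel}\label{sec-main}

\subsection{Notation, and the Two Main Steps.}
We fix
$$
\delta=10^{-5},\quad \alpha=10^8,\quad D=\alpha^2,\qquad n_0=\lfloor d^{1/10}\rfloor,\quad t_0=\lceil d^{\delta/200}\rceil,\quad t_1=t_0^5 .
$$
Throughout, $d$ exceeds a sufficiently large absolute constant. Outside Section~\ref{sec-clt}, the constants $c,C$ are absolute.

\medskip\noindent{\bf Legs and paths.} Let $L=\lfloor 1/p\rfloor$, so that $\frac12<pL\leq1$. We measure time in units of $L$ steps and put $X(t)=S_{tL}$ for $t\in L^{-1}\Z$, and $T=\tau/L$. A {\em leg} is the part between two consecutive integer times.

A {\em path} $\gamma$ is a nearest-neighbour sequence $x_0,\dots,x_k$ in which some indices $0<i<k$ are declared {\em collisions}, and which goes straight at the other ones. Its {\em duration} is $k/L$, and we write $\gamma(t)=x_{tL}$ and $V(\gamma)=\{x_1,\dots,x_{k-1}\}$. The collisions cut $\gamma$ into straight {\em flights}. A path is a {\em trail} if it uses no undirected edge twice. It {\em fits} an environment if, for $0<i<k$, the edges $x_{i-1}x_i$ and $x_ix_{i+1}$ are paired at $x_i$, and $x_i$ is occupied exactly when $i$ is a collision. The {\em weight} of $\gamma$ is $w(\gamma)=\P(\gamma\text{ fits }\omega)$. It is invariant under lattice symmetries and under reversal.

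Segments $X[s,t]$ of the ray are paths, whose collisions are the visits to occupied sites. Their law is stationary (Lemma~\ref{lem-stat}): for a path $\gamma$ from $0$ of duration $t$,
\begin{equation}\label{stat}
\P\big(X[s,s+t]-X(s)=\gamma\big)=\frac{w(\gamma)}{2d}.
\end{equation}

\medskip\noindent{\bf Distances.} Arrange $D\lfloor d/(2D)\rfloor$ of the coordinate axes in an array with $D$ rows. The remaining axes, at least $d/2$ in number, are called {\em spare}. A {\em class} is a column of the array or a single spare axis. Let $\Phi(x)\in\Z^D$ be the vector of row sums of $x\in\Z^d$, and put
$$
\|x\|=L^{-1}|\Phi(x)|_\infty .
$$
All distances refer to this seminorm. Note that $\|\gamma(t)-\gamma(s)\|\leq|t-s|$. The group $\Gr$ of signed permutations of the $D$ rows acts on $\Z^d$ by lattice symmetries. It fixes the spare axes pointwise, preserves the classes and the seminorm, and commutes with $\Phi$.

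A path is {\em $u$-light} if every time interval of length one contains at most $u$ collisions. It has an {\em $r$-loop} if $\|\gamma(t)-\gamma(s)\|\leq(t-s)^{1/5}$ for some times with $t-s\geq r$. For integers $t$, our main quantity is
$$
q(t)=\sup_{y\in\Z^d}\P\big(T\geq t,\ \|X(t)-y\|\leq t^{1/4}\big),\qquad\text{and we put}\quad Q(r,n)=\sum_{r-2\leq t\leq n}q(t).
$$

\begin{prop}[Short times]\label{prop-short}
We have $\P(T\leq n_0)\leq Cd^{-3/5}$, and $q(t)\leq t^{-D/8}$ for $t_0\leq t\leq n_0$.
\end{prop}

\begin{prop}[Bootstrap]\label{prop-step}
Let $n\geq n_0$, and assume that
\begin{equation}\label{H}
q(t)\leq t^{-\alpha}\qquad\text{for }t_0\leq t\leq n.
\end{equation}
Then $q(n+1)\leq(n+1)^{-\alpha}$.
\end{prop}

\begin{proof}[\bf Proof of Theorem~\ref{thm-inf} (assuming Propositions~\ref{prop-short} and~\ref{prop-step})]
By induction, \eqref{H} holds for all $n$. Since $X(T)=0$ if $T<\infty$, we have $\P(t\leq T<t+1)\leq q(t)$. Hence $\P(T<\infty)\leq Cd^{-3/5}+\sum_{t\geq n_0}t^{-\alpha}\leq d^{-1/2}$. The tail bound follows in the same way, because $\tau\geq t/p$ implies $T\geq t$.
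\end{proof}

\subsection{Chains of Ears.}
Let $\eta_1,\eta_2,\dots$ be independent copies of $\omega$, independent also of the ray. Fix trails $\gamma_1,\dots,\gamma_k$, which we call {\em ears}. For $0\leq j\leq k$, put $A_j=V(\gamma_1)\cup\dots\cup V(\gamma_j)$, and let $\omega^j$ be the environment that equals $\eta_j$ on $A_j$ and $\omega$ elsewhere. The set $\Dcal_j$ of {\em defects} consists of
\begin{itemize}
\item the origin, and the endpoints and collision sites of $\gamma_1,\dots,\gamma_j$;
\item the sites of $A_j$ that are occupied in $\omega^j$.
\end{itemize}
If $\gamma_1,\dots,\gamma_j$ fit $\omega$, then the sites of $A_j\setminus\Dcal_j$ are empty in both environments, and so
\begin{equation}\label{agree}
\omega=\omega^j\quad\text{outside }\Dcal_j .
\end{equation}
Let $\nu_j(x)=\P(x\in\Dcal_j)$. Since $pL\leq1$,
\begin{equation}\label{nu}
\sum_x\nu_j(x)\leq 1+2j+\sum_{i\leq j}\big(\text{number of collisions of }\gamma_i+\text{duration of }\gamma_i\big).
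\end{equation}
We say that $(\gamma_1,\dots,\gamma_k)$ is a {\em chain} if every $\gamma_j$ fits $\omega$, starts in $\Dcal_{j-1}$, and satisfies $V(\gamma_j)\cap\Dcal_{j-1}=\emptyset$.

\begin{lemma}[Resampling]\label{lem-chain}
For any trails $\gamma_1,\dots,\gamma_k$ and any event $F$ determined by $\omega^k$,
$$
\P\big((\gamma_1,\dots,\gamma_k)\text{ is a chain},\ F\big)\leq\P(F)\prod_{j=1}^k\nu_{j-1}(\gamma_j(0))\,w(\gamma_j).
$$
\end{lemma}

\begin{proof}
We may assume that $\gamma_j(0)\notin V(\gamma_j)$ for all $j$, since otherwise the left-hand side vanishes. Let $F_j$ be the event that $\gamma_j$ fits $\omega^{j-1}$ and $\gamma_j(0)\in\Dcal_{j-1}$. These two requirements concern different sites, so $\P(F_j)=\nu_{j-1}(\gamma_j(0))w(\gamma_j)$. By \eqref{agree}, all the $F_j$ occur if the sequence is a chain. Now $F_j$ depends only on $\eta_{j-1}$ and on $\omega$ in $A_j\setminus A_{j-1}$, while $F$ depends only on $\eta_k$ and on $\omega$ outside $A_k$. Hence $F_1,\dots,F_k,F$ are independent.
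\end{proof}

\subsection{Gates, and the Main Lemmas.}\label{sec-lemmas}
Let $r\geq t_1$ be an integer. A collision time $t$ of a path $\gamma$ is an {\em $r$-gate} if $\gamma$ is defined on $[t-r,t+r]$ and the following hold.
\begin{enumerate}
\item[(G1)] The step after time $t$ is along a spare axis, and the axes of the flights of $\gamma[t-t_1,t+t_1]$ lie in distinct classes.
\item[(G2)] For all $g\in\Gr$ and all times $a,b\in[0,r]$ with $a\vee b>t_1$,
$$
\big\|\gamma(t-a)-\gamma(t)-g\big(\gamma(t+b)-\gamma(t)\big)\big\|>(a\vee b)^{1/5}.
$$
\item[(G3)] For each integer $a\in[t_1,r]$, there are at most $a^2$ collisions in $(t-a,t+a)$.
\end{enumerate}
These properties are preserved if the steps before $t$ are transformed by one element of $\Gr$ and the steps after $t$ by another. By (G1) and (G2),
\begin{equation}\label{cut}
\gamma[t-r,t),\quad\{\gamma(t)\}\quad\text{and}\quad\gamma(t,t+r]\quad\text{are pairwise disjoint.}
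\end{equation}

Given $n\geq n_0$, we put
$$
m=\lceil n^\delta\rceil,\qquad \ell=m^6,\qquad\text{so that}\quad t_1^2\leq m,\quad m^{-\alpha}\leq n^{-1000},\quad 2d\leq n^{11}.
$$
A trail of integer duration is {\em regular} if it is $m$-light, has no $m$-loop, and each of its segments $\gamma[s,s+3\ell]$ with integer $s$ has an $\ell$-gate.

\begin{lemma}[Regularity]\label{lem-reg}
Assume \eqref{H}. For integers $u\leq n$,
$$\P(T\geq u,\ X[0,u]\text{ is not regular})\leq n^{-990}.$$
\end{lemma}

\begin{lemma}[Pivoting]\label{lem-pivot}
For integers $u\in[n/(2\alpha),n]$ and all $y$,
$$
\P\big(X[0,u]\text{ is regular},\ \|X(u)-y\|\leq4n^{1/4}\big)\leq n^{-D/8}.
$$
\end{lemma}

The error in Lemma~\ref{lem-reg} is much larger than $n^{-\alpha}$, so these two lemmas do not close the bootstrap. We have to allow a bounded number of irregularities, and to control the ray after each of them.

Call $(\gamma_1,\dots,\gamma_k)$ {\em admissible} if $k\leq\alpha$, the ears are $m$-light and fit a common environment, their durations are positive integers with sum at most $n$, and each ear is regular once its last leg is removed. For such a sequence, the sum in \eqref{nu} is at most $n^2$. The trails from a given site with integer duration at most $n$ have total weight at most $2dn$. Hence, summing over the last ear first,
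\begin{equation}\label{total}
\sum_{(\gamma_1,\dots,\gamma_k)\text{ admissible}}\ \prod_{j=1}^k\nu_{j-1}(\gamma_j(0))\,w(\gamma_j)\leq n^{14k}.
\end{equation}

Given an admissible sequence, a {\em link} is a trail $\lambda$ of duration less than $m$ that fits $\omega^k$, has both ends in $\Dcal_k$, satisfies $V(\lambda)\cap\Dcal_k=\emptyset$, and uses no edge of an ear. An $\ell$-gate $t$ of an ear $\gamma$ is {\em sealed} if no link joins $\gamma[t-\ell,t]$ and $\gamma(t,t+\ell]$.

\begin{lemma}[Sealing]\label{lem-seal}
Assume \eqref{H}, and fix an admissible sequence. With probability at least $1-\e^{-\sqrt m}$, the environment $\omega^k$ has the following properties.
\begin{enumerate}
\item[(i)] Every leg of every ear contains at most $m$ sites that are occupied in $\omega^k$.
\item[(ii)] On every ear, every open time interval of length $\ell^7$ contains a sealed gate.
\end{enumerate}
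\end{lemma}

\subsection{Proof of Proposition~\ref{prop-step} (assuming Proposition~\ref{prop-short} and Lemmas~\ref{lem-reg}--\ref{lem-seal}).}
Fix $y$. It suffices to show that
\begin{equation}\label{goal}
\P\big(T\geq n,\ \|X(n)-y\|\leq2n^{1/4}\big)\leq 5n^{-2\alpha}.
\end{equation}
We work on $\{T\geq n\}$ and discard four events of probability at most $n^{-2\alpha}$ each. The first is that $X[0,n]$ is not $m$-light; see Lemma~\ref{lem-elem}(a).

\medskip\noindent{\bf Step 1: Extracting a chain.}
Suppose that $j\geq0$ ears have been chosen, as segments of $X[0,n]$ on non-overlapping time intervals. Call the remaining intervals {\em gaps}, and cut the gaps into {\em pieces} at all visits to $\Dcal_j$. Every piece starts in $\Dcal_j$, and it ends in $\Dcal_j$ or at time $n$.

We stop if $j=\alpha$ or if all pieces have duration less than $m$. Otherwise we take the first piece of duration at least $m$. The ear $\gamma_{j+1}$ is its initial segment of duration $u$, where $u\geq m$ is the smallest integer for which one of the following holds:
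\begin{enumerate}
\item[(A)] the segment is not regular;
\item[(B)] its endpoint is within distance $u^{1/5}$ of the origin or of an earlier ear;
\item[(C)] the rest of the piece has duration less than one.
\end{enumerate}
This produces an admissible chain $(\gamma_1,\dots,\gamma_k)$. If the piece ends in $\Dcal_j$, then (C) implies (B). So an ear that satisfies neither (A) nor (B) ends after time $n-1$, and there is at most one such ear.

Fix the earlier ears, a starting point and $u$. The origin and the earlier ears are covered by $n+1$ balls of radius one. By Lemma~\ref{lem-reg} and \eqref{H}, the trails satisfying (A) or (B) have total weight at most $2d\,(n^{-990}+(n+1)m^{-\alpha})$. In the summation leading to \eqref{total}, such an ear therefore contributes at most $n^{-900}$ in place of $n^{14}$. By Lemma~\ref{lem-chain}, we reach $k=\alpha$ with probability at most
$$
\alpha\,n^{14-900(\alpha-1)}\leq n^{-2\alpha}.
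$$
We discard this event. We also discard the event that the conclusion of Lemma~\ref{lem-seal} fails for the chain that we have produced. By Lemma~\ref{lem-chain} and \eqref{total}, it has probability at most $\alpha n^{14\alpha}\e^{-\sqrt m}\leq n^{-2\alpha}$.

Now there are at most $\alpha$ gaps, and all pieces have duration less than $m$. By \eqref{agree}, and since $X[0,n]$ is a trail, every piece is a link, except possibly one that ends at time $n$.

\medskip\noindent{\bf Step 2: Gaps have small diameter.}
Let $z_0,z_1,\dots$ be the successive points of $\Dcal_k$ visited in one gap. We claim that $f(i)=\|z_i-z_0\|$ never exceeds $\ell^8/2$.

Suppose that it does. For each endpoint $z$ of an ear, remove from $[0,\ell^8/2]$ the numbers within $2\ell$ of $\|z-z_0\|$. An interval of length $2\ell^7$ remains, and $f$ crosses it with increments smaller than $m$. Hence there are consecutive points $z_i,\dots,z_{i'}$, all at distance more than $2\ell$ from the endpoints of the ears, with $\|z_i-z_{i'}\|\geq\ell^7$.

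Each of these points is visited by an ear at a time more than $2\ell$ from both ends of that ear. By the minimality of $u$ in (B), its distance from all earlier ears exceeds $(2\ell)^{1/5}-1>m$. So $z_i,\dots,z_{i'}$ lie on one and the same ear, say at times $s_i,\dots,s_{i'}$. Consecutive times differ by at most $m^5<\ell$, because there is no $m$-loop before the last leg. On the other hand, $|s_i-s_{i'}|\geq\ell^7$, so there is a sealed gate $t$ strictly between $s_i$ and $s_{i'}$. Some consecutive pair of times has one member in $[t-\ell,t]$ and the other in $(t,t+\ell]$. The corresponding piece is a link across a sealed gate, a contradiction.

\medskip\noindent{\bf Step 3: Gaps are short.}
We show that every gap has duration at most $\ell^{442}$.

Suppose first that $\ell^{40}>n_0$, so that $d\leq\ell^{400}$. The set $\{z_0,z_1,\dots\}$ has diameter at most $\ell^8$. Apart from its last leg, an ear can therefore visit it only during a time interval of length $\ell^{40}$. By lightness and Lemma~\ref{lem-seal}(i), the set has at most $Cm\ell^{40}\leq\ell^{41}$ points. A trail leaves each point at most $2d$ times. Hence the gap has duration at most $2dm\ell^{41}\leq\ell^{442}$.

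If $\ell^{40}\leq n_0$, we discard the event that $\|X(s+\ell^{40})-X(s)\|\leq\ell^{10}$ for some integer $0\leq s\leq n-\ell^{40}$. By \eqref{stat} and Proposition~\ref{prop-short}, it has probability at most $n\ell^{-5D}\leq n^{-2\alpha}$. During a gap the ray stays in a set of diameter $\ell^8+2m$, so the gap has duration at most $\ell^{40}+2$.

\medskip\noindent{\bf Step 4: The longest ear.}
The total duration of the gaps is at most $\alpha\ell^{442}\leq n^{1/4}$. Let $\Delta_j$ be the displacement of $\gamma_j$. On the event in \eqref{goal}, we have $\|\sum_j\Delta_j-y\|\leq3n^{1/4}$. Let $\gamma_i$ be a longest ear. Without its last leg, it is a regular trail of duration at least $n/(2\alpha)$, whose displacement is within $4n^{1/4}$ of $y-\sum_{j\neq i}\Delta_j$.

We sum the bound of Lemma~\ref{lem-chain} over all such admissible sequences, with $k$ and $i$ fixed. First we fix the ears up to translation and sum over their starting points, which gives a factor at most $n^{2k}$. Then we sum over $\gamma_i$, which gives at most $2dn\cdot n^{-D/8}$ by Lemma~\ref{lem-pivot}. Each of the other ears gives at most $2dn$. Summing over $k$ and $i$, we obtain at most $\alpha^2n^{14\alpha-D/8}\leq n^{-2\alpha}$. This proves \eqref{goal}. \qed

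\section{Short Times: Proof of Proposition~\ref{prop-short}}\label{sec-short}

Consider the trail $X[0,n_0\wedge T]$. Call a flight a {\em repeat} if the class of its axis was used by an earlier flight. If the trail is $t_0$-light, it has at most $n_0^2$ flights. By Lemma~\ref{lem-elem}(d), each of the first $n_0^2$ flights is a repeat with conditional probability at most $2Dn_0^2/d$. So the probability of at least $j$ repeats among them is at most $(Cd^{-3/5})^j$.

A closed trail contains a repeat. Together with Lemma~\ref{lem-elem}(a), this gives the first assertion. It also shows that
\begin{equation}\label{few}
\P\big(X[0,n_0\wedge T]\text{ is $t_0$-light and has at most $D$ repeats}\big)\geq1-d^{-D/2}.
\end{equation}

Let $t_0\leq t\leq n_0$, and suppose that $T\geq t$ and that the event in \eqref{few} occurs. By Lemma~\ref{lem-elem}(b) with $u=t^{1/10}$, at least $\lfloor t^{9/10}\rfloor$ flights are completed by time $t$, except with probability $\e^{-t^c}$. A flight that is not a repeat runs through unvisited sites. Given the past, it therefore has at least $L$ steps with probability $(1-p)^{L-1}\geq1/\e$. By Chernoff's bound, at least $t^{9/10}/6$ of the first $\lceil t^{9/10}/2\rceil$ such flights are that long, except with probability $\e^{-t^c}$. At most $D$ of their axes are used again. Hence $X(t)$ has at least $t^{9/10}/7$ coordinates of modulus at least $L$.

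The law of $(T,X(t))$ is invariant under all signed permutations of the $d$ axes. Apply a uniformly random one to a fixed vector with that many large coordinates. By the tail bound for the hypergeometric law, every row of the array receives at least $ct^{9/10}$ of them, except with probability $\e^{-t^c}$. The signs are independent, so Lemma~\ref{lem-LO} gives
$$
q(t)\leq d^{-D/2}+3\e^{-t^c}+\big(Ct^{1/4-9/20}\big)^D\leq t^{-D/8}.
$$
This proves the second assertion. \qed

\section{Gates: Proofs of Lemmas~\ref{lem-reg}--\ref{lem-seal}}\label{sec-gates}

\subsection{Proof of Lemma~\ref{lem-reg}.}
We first show that a gate is likely to remain a gate on a larger scale.

\begin{lemma}\label{lem-up}
For integers $t_1\leq r'\leq r$, the probability that $T\geq3r$ and some $r'$-gate $t\in[r,2r]$ of $X[0,3r]$ is not an $r$-gate is at most $Cr^2Q(r',3r)+3r\exp(-(r'/2)^{1/3})$.
\end{lemma}

\begin{proof}
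By Lemma~\ref{lem-elem}(a) and (c), we may assume that $X[0,3r]$ is $(r'/2)$-light and has no $r'$-loop. Then an $r'$-gate $t$ satisfies (G3) and \eqref{cut} on scale $r$. Only (G2) can fail, and only with $a\vee b>r'$.

Fix $t$, and let $\gamma^-$ and $\gamma^+$ be the two trails of duration $r$ that leave $X(t)$ backwards and forwards. By \eqref{cut}, the weight of $X[t-r,t+r]$ is $w(\gamma^-)\frac p{2d-1}w(\gamma^+)$. By \eqref{stat}, every such pair, taken up to translation, is therefore at most $2p$ times as likely as it is for two independent rays.

If (G2) fails with $b\geq a$, then $u=\lfloor b\rfloor\geq r'$ satisfies $\|\gamma^+(u)-g^{-1}\gamma^-(\lfloor a\rfloor)\|\leq u^{1/4}$, where both trails are started at the origin. The case $a\geq b$ is symmetric. For independent rays, the probability of failure is thus at most $2|\Gr|(r+1)Q(r',r)$. We sum over the $rL+1$ values of $t$ and use $pL\leq1$.
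\end{proof}

Let $\pi(r)=\P(T\geq3r,\ X[0,3r]\text{ has no $r$-gate})$.

\begin{lemma}\label{lem-pi}
Assume \eqref{H}. Then $\pi(r)\leq r^{-\alpha/3}$ for $t_1^2\leq r\leq n/3$.
\end{lemma}

\begin{proof}
First let $3r\leq n_0$. Suppose that the event in \eqref{few} occurs, that every time interval of length $t_0$ contains a collision, and that among any $t_0$ consecutive flights one is along a spare axis. By \eqref{few} and Lemma~\ref{lem-elem}(b) and (d), this fails on $\{T\geq3r\}$ with probability at most $2d^{-D/2}$. The times within $t_1$ of a repeat are covered by $D$ intervals of length $3t_1$, so $[r,2r]$ contains an interval of length $t_1$ that avoids them. In this interval some collision is followed by a step along a spare axis, and that collision is a $t_1$-gate. By Lemma~\ref{lem-up} and Proposition~\ref{prop-short},
$$
\pi(r)\leq 3d^{-D/2}+Cr^2t_0^{-D/8}\leq r^{-\alpha/3}.
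$$

For $3r>n_0$ we use induction on $r$, with $r'=\lceil\sqrt r\,\rceil\in[t_1^2,r)$. Suppose that $X[0,r]$ is an $r'$-light trail without $r'$-loops and without $r'$-gates. For $j=1,2,3$, let $\gamma_j$ be its segment of duration $3r'$ that starts at the last visit to $\Dcal_{j-1}$. This visit occurs less than $r'$ after the end of $\gamma_{j-1}$, or after time $0$ if $j=1$. So the three segments exist, and they form a chain. The trails of duration $3r'$ from a given site that have no $r'$-gate have total weight $2d\,\pi(r')$. By Lemma~\ref{lem-chain}, \eqref{nu} and $2d\leq r^{11}$, our supposition has probability at most
$$
\big(r^2\cdot2d\,\pi(r')\big)^3\leq r^{39-\alpha/2}.
$$
By \eqref{stat}, the same holds for $X[r,2r]$. Adding the errors from Lemma~\ref{lem-elem}(a), (c) and Lemma~\ref{lem-up}, which are at most $Cr^{3-\alpha/2}$ by \eqref{H}, we get $\pi(r)\leq r^{40-\alpha/2}\leq r^{-\alpha/3}$.
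\end{proof}

By \eqref{stat} and Lemma~\ref{lem-elem}, the probability in Lemma~\ref{lem-reg} is now at most
$n\big(\e^{-m^{1/3}}+Q(m,n)+\pi(\ell)\big)\leq n^{-990}$. \qed

\subsection{Proof of Lemma~\ref{lem-pivot}.}\label{sec-pivot}
Every interior index $i$ of a path imposes a requirement on the environment at $x_i$. The weight $w$ is the product over $i$ of the conditional probability of this requirement, given those of the earlier visits to $x_i$. Define $\widetilde w$ in the same way, but conditioning only on the visits made during the last $\ell$ units of time, and with a factor zero if the condition is impossible. The paths from $0$ of a given duration have total $\widetilde w$-weight at most $2d$. On regular trails, $\widetilde w=w$.

Cut $[0,u]$ into blocks $[3\ell j,3\ell(j+1)]$, ignoring the remainder. Let $\zeta_j$ be uniform on $\{1,\dots,\ell^2\}$, independently of each other and of the ray. The $\zeta_j$-th collision in the closed middle third of block $j$ is called a {\em pivot} if it exists and is an $\ell$-gate. On a regular trail, each block contains a pivot with probability at least $\ell^{-2}$, independently. So there are at least $n^{9/10}+1$ pivots, except with probability $\e^{-\sqrt n}$.

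Fix $\zeta$. On the paths with $k$ pivots, let $(g_1,\dots,g_k)\in\Gr^k$ act by applying $g_i$ to all steps between the $i$-th pivot and the next pivot, or the end of the path. Collision times are kept. Whether a block contains a pivot depends only on that block, and is unchanged by the action. Hence this is a group action.

It preserves $\widetilde w$. Indeed, by \eqref{cut}, two visits to a site at most $\ell$ units of time apart lie strictly within one of the stretches between pivots, and that stretch is moved by a lattice symmetry. At a pivot, the factor is $p/(2d-1)$ both before and after the action.

Consider the orbit of a regular trail with $k\geq n^{9/10}+1$. Let $y_0,\dots,y_k$ be the displacements of its stretches. Pivots are at least $2\ell$ apart and there is no $m$-loop, so $\|y_i\|\geq1$ for $0<i<k$. For a uniform element of the orbit, $\Phi$ maps the endpoint to $\Phi(y_0)+\sum_{i\geq1} g_i\Phi(y_i)$, with independent uniform $g_i$. Each $g_i$ sends a largest entry of $\Phi(y_i)$ to a uniform row. So every row receives at least $k/(2D)$ entries of modulus at least $L$, except with probability $D\e^{-ck}$. Applying Lemma~\ref{lem-LO} to the signs, we see that the fraction of the orbit that ends within $4n^{1/4}$ of $y$ is at most $Cn^{-D/5}$.

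Summing over the orbits and averaging over $\zeta$ gives the bound $Cn^{-D/5}+\e^{-\sqrt n}\leq n^{-D/8}$. \qed

\subsection{Proof of Lemma~\ref{lem-seal}.}
A leg has at most $L+1$ sites, so (i) fails with probability at most $n2^m/m!$. For (ii), we first show that an $\ell$-gate $t$ of an ear $\gamma$ is sealed with probability at least $1/2$.

The reversal of a link is a link. So we only consider links from a site $x\in\gamma[t-\ell,t]$ to $\gamma(t,t+\ell]$. Whether a trail $\lambda$ with $x\notin V(\lambda)$ fits $\omega^k$ does not depend on the environment at $x$. The probability that there is a link of a given kind from $x$ is therefore at most $2d\,\nu_k(x)$ times the probability that a ray from $x$ begins with a trail of that kind. By (G3), and since the ears fit a common environment,
\begin{equation}\label{nuloc}
\sum_{x\in\gamma[t-a,t]}\nu_k(x)\leq3a^2\qquad\text{for integers }a\in[t_1,\ell].
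\end{equation}

\medskip\noindent{\bf Long links.} Let the duration lie in $[u,u+1)$, for an integer $t_0\leq u<m$. By (G2), both ends of the link are visited by $\gamma$ within time $(u+1)^5$ of $t$. At time $u$, the link is then in one of $(u+1)^5$ fixed balls of radius two. By \eqref{nuloc} and \eqref{H}, such a link exists with probability at most
$$
\sum_{u\geq t_0}6d\,(u+1)^{15}u^{-\alpha}\leq\tfrac14 .
$$

\medskip\noindent{\bf Short links.} If the duration is less than $t_0$, then by (G2) both ends lie on $\gamma[t-t_1,t+t_1]$. Let $\mathcal A$ be the set of axes used by this segment, so that $|\mathcal A|\leq t_1^2+1$. The displacement of the link is supported on $\mathcal A$. By (G1), it has a positive component in the direction of the step of $\gamma$ after time $t$. If the link were a single flight, then (G1) would force it to start at $\gamma(t)$ with that very step, which is forbidden. So it has at least two flights.

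Call a flight of the link {\em tied} if its axis is in $\mathcal A$ or was used by an earlier flight of the link. Some flight is along the axis of the gate, and it is tied. Take any other flight. Either its axis is in $\mathcal A$, or that axis is used at least twice, since the displacement along it vanishes. In both cases we find a second tied flight.

By Lemma~\ref{lem-elem}(a) and (d), a ray begins with a trail of duration less than $t_0$ having two tied flights with probability at most $t_0\e^{-t_0^{1/3}}+(4t_1^3/d)^2$. Here we used that a $t_0$-light trail of this duration has at most $t_1$ flights. By \eqref{nuloc}, a short link exists with probability at most $Ct_1^8/d\leq\frac14$.

\medskip\noindent{\bf Independence.} On each ear, select one gate in every interval $[2j\ell^6,2j\ell^6+3\ell]$ that ends before the last leg. As there is no $m$-loop, the selected gates of an ear are at mutual distance more than $\ell^{6/5}>4\ell$. Whether a gate is sealed depends only on $\omega^k$ within distance $2\ell$ of it. So these events are independent along each ear. Every open time interval of length $\ell^7$ contains at least $\ell/3$ consecutive selected gates. Hence (ii) fails with probability at most $n2^{-\ell/3}$. \qed

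\section{Proof of Theorem~\ref{thm-clt}: Martingale Approximation}\label{sec-clt}

Now $d$ and $p$ are fixed, constants may depend on them, and \eqref{H} holds for every $n$. Let $\P_\infty=\P(\,\cdot\,|\,T=\infty)$. The event $\{T=\infty\}$ is shift invariant. By \eqref{stat}, the two-sided sequence of steps and collision indicators is therefore stationary under $\P_\infty$. Let $\Fcal_t$ be generated by the path $X(-\infty,t]$, and note that $\{T=\infty\}\in\Fcal_0$.

\begin{lemma}\label{lem-erg}
This sequence is ergodic under $\P_\infty$ for the shift by one step.
\end{lemma}

\begin{proof}
An invariant event $I$ agrees almost surely with an event $I^+$ that depends only on the forward half of the sequence and is unaffected by deleting finitely many initial terms. It also agrees with such an event $I^-$ for the backward half. Suppose that $0<\P_\infty(I)<1$.

Take two rays from the origin in independent environments. With positive probability both are infinite, the first lies in $I^-$ when read as a backward half, and the second does not lie in $I^+$. Only finitely many pairs of their legs meet, because $\sum_{a,b}q(a\vee b)<\infty$. Consider their last exits from a large box. We find a box $\Lambda$ and distinct directed edges $e^-,e^+$ leaving it such that, with positive probability, the rays from $e^-$ and $e^+$ are infinite, never return to $\Lambda$, are disjoint outside $\Lambda$, and are of the two given types.

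Weights of disjoint paths multiply, so this event has the same probability when the two rays use a common environment. It is independent of the environment in $\Lambda$, which with positive probability joins the reversal of $e^-$ to $e^+$. Thus $\P_\infty(I^-\setminus I^+)>0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem-cond}
For integers $n\geq1$, we have $\E_\infty\big[\,|\E_\infty[X(n)\,|\,\Fcal_0]|^2\big]^{1/2}\leq Cn^{1/10}$.
\end{lemma}

\begin{proof}
Let $n$ be large, let $m,\ell$ be as in Section~\ref{sec-lemmas}, and define pivots on $[0,n]$ as in Section~\ref{sec-pivot}. Let $G'$ be the event that there is a pivot before time $n^{1/10}$. Let $G\subset G'$ be the event that, in addition, no site visited at a time in $[0,n]$ was also visited more than $\ell$ units of time earlier. By Lemma~\ref{lem-reg} and the argument for Lemma~\ref{lem-elem}(c),
$$
\P_\infty(G^{\rm c})\leq C\big(n^{-990}+\e^{-n^{1/20}}+nQ(m,\infty)\big)\leq n^{-10}.
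$$

Given $\Fcal_0$, the law of $X[0,n]$ is the product of the one-step conditional probabilities, with all earlier visits taken into account. Let $\widetilde\P$ be the corresponding sub-probability measure with memory $\ell$, again with independent $\zeta$. The two measures agree on $G$, so $\widetilde\P(G^{\rm c})\leq\P_\infty(G^{\rm c}\,|\,\Fcal_0)$. On $G'$, the measure $\widetilde\P$ is invariant under applying $-{\rm id}\in\Gr$ to all steps after the first pivot. These steps therefore contribute zero to the integral of $\Phi(X(n))$ over $G'$. Consequently,
$$
\big|\E_\infty[\Phi(X(n))\,|\,\Fcal_0]\big|_\infty\leq Ln^{1/10}+2Ln\,\P_\infty(G^{\rm c}\,|\,\Fcal_0).
$$
The right-hand side has $L^2$-norm at most $Cn^{1/10}$. The same bound holds for $\Phi$ composed with any lattice symmetry. Every coordinate is a linear combination of components of these maps.
\end{proof}

We use the following result. Let $\Sigma_N$ be the partial sums of a centred, square-integrable, stationary and ergodic sequence, adapted to a stationary filtration, and suppose that $\sum_NN^{-3/2}\|\E[\Sigma_N|\Fcal_0]\|_{L^2}<\infty$. Then $\Sigma_N$ differs by $o(\sqrt N)$ in $L^2$ from a martingale with stationary ergodic increments \cite{MW00}. Moreover, $N^{-1/2}\Sigma_{\lfloor Nt\rfloor}$ converges to a Brownian motion with variance $\lim_N\E[\Sigma_N^2]/N$ \cite{PU05}.

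\begin{proof}[\bf Proof of Theorem~\ref{thm-clt}]
The steps are bounded, and they are centred by symmetry. By Lemmas~\ref{lem-erg} and~\ref{lem-cond}, the quoted result applies to each coordinate of $S_N$. This gives tightness. The martingale central limit theorem identifies the limit of the vector as a Brownian motion. By lattice symmetry, its covariance is $\sigma^2$ times the identity, for some $\sigma\in[0,\infty)$.

It remains to show that $\sigma>0$. Let $s_N$ be the $L^2(\P_\infty)$-norm of one coordinate of $S_N$. By stationarity and Lemma~\ref{lem-cond}, we have $|s_{2N}^2-2s_N^2|\leq Cs_NN^{1/10}$, and hence $|s_{2N}-\sqrt2s_N|\leq CN^{1/10}$. Summing along $N,2N,4N,\dots$ gives
$$
|N^{-1/2}s_N-\sigma|\leq CN^{-2/5}.
$$
If $\sigma=0$, then $s_N\leq CN^{1/10}$. This contradicts $\P_\infty(\|X(n)\|\leq n^{1/4})\leq Cq(n)\to0$.
\end{proof}

\section{Technical Estimates}\label{sec-tech}

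\begin{lemma}\label{lem-stat}
The identity \eqref{stat} holds for every time $s$.
\end{lemma}

\begin{proof}
Multiply its left-hand side by $2d$, decompose according to $S_1$ and $X(s)$, and translate by $-X(s)$. The result is the expected number of directed edges $e$ such that the ray started from $e$ follows $\gamma$ from time $s$ on. In every environment, moving $sL$ steps is a bijection of the set of directed edges. So this number is one if $\gamma$ fits $\omega$, and zero otherwise.
\end{proof}

\begin{lemma}\label{lem-elem}
Let $n\geq1$ be an integer.
\begin{enumerate}
\item[(a)] For $u\geq t_0$, we have $\P(X[0,n\wedge T]\text{ is not $u$-light})\leq n\e^{-u^{1/3}}$.
\item[(b)] For $u\geq6$, the probability that some open interval of length $u$ in $[0,n]$ contains no collision is at most $n\e^{-u/3}$.
\item[(c)] For $r\geq t_1$, we have $\P(X[0,n\wedge T]\text{ has an $r$-loop})\leq nQ(r,n)$.
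\item[(d)] Suppose that the ray has followed a trail with at most $d/4$ collisions and has arrived at an occupied site. Given this, and given any set of $s$ axes, the next step is along one of them with probability at most $3s/(2d)$. The same bound holds for the first step.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A flight is determined by its two ends, and a trail does not traverse a flight twice. So a trail with $N$ distinct collision sites has at most $N^2$ collisions. If the trail is not $u$-light, then the ray meets at least $\sqrt{u/2}$ distinct occupied sites during some interval $(j,j+1]$ with $j$ an integer. By stationarity, the number of such sites is dominated by a binomial variable with parameters $L$ and $p$. This variable is at least $N$ with probability at most $1/N!$.

(b) The interval contains $(j,j+k]$ for some integer $j$, where $k=\lceil u\rceil-2$. A ray without collisions is straight. So for each $j$ the probability is $(1-p)^{kL}\leq\e^{-k/2}$.

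(c) Round the two times inwards to integers $j$ and $j+u$. Then $u\geq r-2$, the segment $X[j,j+u]$ is a trail, and $\|X(j+u)-X(j)\|\leq(u+2)^{1/5}+2\leq u^{1/4}$. Now use \eqref{stat}.

(d) The incoming edge has not been used before. Its partner is therefore uniform among the other edges at this site whose pairing has not been revealed. There are at least $2d-d/2-1$ of them.
\end{proof}

\begin{lemma}\label{lem-LO}
For $1\leq i\leq D$, let $Y_i=\sum_j\varepsilon_{ij}a_{ij}$ be finite sums with independent uniform signs $\varepsilon_{ij}$. Suppose that for each $i$ at least $k\geq1$ of the numbers $a_{ij}$ have modulus at least $L$. Then
$$
\P\big(|Y-z|_\infty\leq\rho L\big)\leq(C\rho/\sqrt k)^D\qquad\text{for all }z\in\mathbb R^D\text{ and }\rho\geq1 .
$$
\end{lemma}

\begin{proof}
Fix $i$, and condition on all signs except those of $k$ large terms. By Erd\H os' theorem \cite{E45}, $Y_i$ lies in a given open interval of length $2L$ with probability at most $2^{-k}\binom k{\lfloor k/2\rfloor}\leq k^{-1/2}$. Cover $[z_i-\rho L,z_i+\rho L]$ by $C\rho$ such intervals, and use the independence of $Y_1,\dots,Y_D$.
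\end{proof}

\end{document}
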